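\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,fullpage}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
 \newtheorem{example}[thm]{Example}
 \newtheorem{defn}[thm]{Definition}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\AC{\mathrm{AC}}
\def\Ov{\mathrm{Ov}}
\def\Vol{\mathrm{Vol}}
\def\wt{\widetilde}

\title{Rack cochains and the asymptotic crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the asymptotic crossing number of a knot $C$, introduced by Freedman and He, is at least one sixteenth of the simplicial volume $\|C\|$ of its exterior. Consequently, a satellite with companion $C$ and winding number $w$ has at least $w^2\|C\|/16$ crossings, and the energy of a knotted flux tube is bounded from below in terms of hyperbolic volume. The proof expresses the volume as the value of a rack cochain on a link diagram. Two explicit primitives remove all self-crossings from this expression, and a random folding of a Bass--Serre tree divides the weight of every other crossing by the product of the winding numbers.
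\end{abstract}
\keywords{Asymptotic crossing number, satellite knot, simplicial volume, rack cohomology, bounded cohomology, Bass--Serre tree.}
\subjclass[2020]{57K10, 57K12, 57K32, 20E08.}

\maketitle
\tableofcontents

\section{Introduction}

Let $C\subset S^3$ be a non-trivial knot, and $V$ a closed tubular neighborhood of~$C$. An oriented link in the interior of $V$ represents some multiple $w[C]\in H_1(V)$, and $w$ is called its \textit{winding number}. If one draws a \textit{satellite} $K\subset V$ along a diagram of~$C$, then each crossing of $C$ turns into at least $w^2$ crossings of~$K$. The \textit{satellite crossing number conjecture} says that no other diagram can do better. It predicts
\[c(K)\geqslant w^2\,c(C),\]
even with the wrapping number in place of $w$; see \cite{BM} and \cite[Problem 1.67]{Kirby}. M.~Lackenby \cite{La} proved $c(K)\geqslant c(C)/10^{13}$, with no factor depending on~$w$. Other estimates come from adequate diagrams \cite{JP} and from the arc index \cite{Ke}.

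A closely related problem arose in fluid dynamics. For disjoint links $L_1,L_2$, let $\Ov(L_1,L_2)$ be the least number of times $L_1$ passes over $L_2$ in a diagram of $L_1\cup L_2$. Self-crossings are not counted. In 1991, M.~Freedman and Z.-X.~He \cite{FH} defined the \textit{asymptotic crossing number}
\[\AC(C)=\inf\frac{\Ov(L_1,L_2)}{|d_1d_2|},\]
where $L_1,L_2$ run over disjoint links in $V$ with non-zero winding numbers $d_1,d_2$; see also \cite{CKS}. They showed that $\AC(C)$ bounds from below the energy of divergence-free vector fields in~$V$, and conjectured that $\AC(C)=c(C)$. They also proved $\AC(C)\geqslant 2g(C)-1$, where $g$ is the genus. To our knowledge, this has remained the only general lower bound for $\AC$ in the literature. It does not even show that $\AC$ is unbounded on knots of genus one.

Besides the genus, the basic geometric lower bound for the crossing number is the \textit{simplicial volume} $\|C\|$ of the knot exterior. It is the total volume of the hyperbolic pieces of the exterior, divided by the volume $v_3\approx 1.015$ of the regular ideal tetrahedron \cite{Gr,So}. One has $c(C)\geqslant\|C\|/4$. Thus the two conjectures predict that $\AC(C)$ and $c(K)/w^2$ grow at least linearly with $\|C\|$.

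\medskip
In this paper we prove both predictions, for all knots and all patterns:
\[\AC(C)\geqslant\frac{\|C\|}{16},\qquad\qquad c(K)\geqslant\frac{w^2\,\|C\|}{16}\]
(Theorem~\ref{T:main} and Corollary~\ref{C:sat}). We do not decide the conjectures themselves. However, our inequalities establish them, in the winding number form and up to a constant factor, on every class of knots whose volume is comparable to their crossing number. Such classes exist already in genus one (Example~\ref{Ex:double}).

Our tool is the \textit{rack complex} of R.~Fenn, C.~Rourke, and B.~Sanderson \cite{FRS}. A link diagram defines a $2$-cycle in this complex, with one term per crossing, and A.~Inoue and Y.~Kabaya \cite{IK} showed how to compute volumes from this cycle. Rack cochains have been used before to count triple points \cite{SS} and Reidemeister moves \cite{CESS}. We also use the extension of bounded cocycles along a Bass--Serre tree, which goes back to M.~Gromov \cite{Gr}; see \cite{BBF}. Together these methods bound $\|C\|$ by the total number of crossings of a two-component satellite $K_1\cup K_2$. Two difficulties remain: the self-crossings must be discarded, and the factor $d_1d_2$ must be gained. We handle both with one construction. For each $i$ we choose at random one of the $d_i$ strands of $K_i$ in every lift of~$V$, and fold the tree along the meridians of all the other strands. Each of the two choices supplies a primitive of the volume cocycle, and these primitives cancel the self-crossings. Since the choices are independent, any other crossing survives the folding with probability at most $1/(d_1d_2)$.

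Two questions are left open:
\begin{enumerate}
\item Does $\AC(C)\geqslant \Vol(C)/v_8$ hold for hyperbolic knots? Here $v_8\approx 3.664$ is the volume of the regular ideal octahedron. By \cite{CKP}, this constant would be optimal.
\item Can the winding number be replaced with the wrapping number in our bound for satellites?
\end{enumerate}

\section{Rack chains and simplicial volume}\label{S:Rack}

This section collects the classical facts we need, and ends with a cochain-level identity that will later eliminate the self-crossings. All groups act on the right, and $x^y=y^{-1}xy$.

An \emph{$n$-cochain} on a set $S$ is an alternating function $S^{n+1}\to\RR$. We extend it multilinearly to formal combinations of points. The coboundary is
\[\delta b(z_0,\ldots,z_{n+1})=\sum_j(-1)^j\,b(z_0,\ldots,\widehat{z_j},\ldots,z_{n+1}).\]

Let $W$ be a link exterior, $\wt W$ its universal cover, and $S$ a $\pi_1(W)$-set. Suppose the components of $\partial\wt W$ are equivariantly labeled by points of~$S$. Extend this labeling to an equivariant map of sets $\nu\colon\wt W\to S$. An invariant $3$-cocycle $\theta$ on $S$ then defines a singular cocycle $\nu^*\theta$ on $(W,\partial W)$: lift a simplex to $\wt W$, and evaluate $\theta$ on the labels of its vertices. The class of $\nu^*\theta$ does not depend on the extension~$\nu$. We write $\langle\theta,W\rangle$ for its value on the fundamental class. As usual, this number can also be computed from a triangulation with both ideal and ordinary vertices, as the signed sum of the values of $\theta$ on the tetrahedra.

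Fix a non-trivial knot $C$, with exterior $M=S^3\setminus\operatorname{int}V$. Put $G=\pi_1(M)$, and let $P=\langle m,\ell\rangle\cong\ZZ^2$ be the peripheral subgroup, with meridian $m$ and longitude~$\ell$. The components of $\partial\wt M$ form the $G$-set $P\backslash G$.

\begin{lem}\label{L:dual}
The simplicial volume $\|C\|$ is the supremum of $\langle f,M\rangle$ over all $G$-invariant $3$-cocycles $f$ on $P\backslash G$ with $|f|\leqslant1$.
\end{lem}

\begin{proof}
This combines three standard results, all of which can be found in \cite{Fr}. First, by duality, $\|C\|$ is the supremum of the values on $[M,\partial M]$ of the classes in $H^3_b(M,\partial M)$ of seminorm less than~$1$. Second, since $P$ is amenable, $H^3_b(M,\partial M)\to H^3_b(M)$ is an isometric isomorphism \cite{Gr,BBF}. Third, since $G$ acts on $P\backslash G$ with amenable stabilizers, the bounded invariant cochains on this set compute $H^3_b(M)$ isometrically, via $f\mapsto\nu^*f$. As $\nu^*f$ vanishes on $\partial M$, it also represents the corresponding relative class.
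\end{proof}

For a hyperbolic knot one can simply take for $f$ the signed volume of ideal tetrahedra, divided by~$v_3$.

Now let $L$ be an oriented link with exterior $E$ and group~$\Gamma$. By a \emph{meridian} we mean any conjugate of a positive meridian of a component of~$L$. The meridians form a rack $Q\subset\Gamma$ under conjugation. Let $U$ be a $\Gamma$-set such that
\begin{equation}\label{E:fixed}
\text{every $x\in Q$ has exactly one fixed point in $U$.}
\end{equation}
Inside the arguments of a cochain, this point will also be denoted by~$x$. It is fixed by the centralizer of~$x$. So \eqref{E:fixed} determines an equivariant labeling of the components of $\partial\wt E$ by~$U$.

We write the rack complex of $Q$ with coefficients in $U$ in the algebraic notation of \cite{CFLM}. In degrees $1$ and $2$ it has bases $pe_x$ and $pe_xe_y$, where $p\in U$ and $x,y\in Q$. The boundary is the derivation determined by $\partial e_x=1-x$ and $e_xy=ye_{x^y}$:
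\begin{equation}\label{E:boundary}
\partial(pe_xe_y)=pe_y-(px)e_y-pe_x+(py)e_{x^y}.
\end{equation}

Take a diagram $D$ of~$L$. Color its arcs by their Wirtinger generators. Color its regions by points of $U$, so that $p$ becomes $px$ when one crosses an arc of color $x$ in the normal direction. Around a crossing one sees an over-arc $y$, under-arcs $x,x^y$, and regions $p,px,py,pxy$. Put
\[z(D)=\sum_{\text{crossings}}\pm\, pe_xe_y,\]
each term being taken with the sign of its crossing. The four terms of \eqref{E:boundary} correspond to the four edges of $D$ leaving the crossing, and each edge occurs twice with opposite signs. Hence $\partial z(D)=0$.

Fix a point $o\in U$. To a $\Gamma$-invariant $3$-cocycle $\theta$ on $U$ we associate the rack cochain
\begin{equation}\label{E:Theta}
\Theta(pe_xe_y)=\theta(o-oy^{-1},\,p-px,\,x,\,y).
\end{equation}
The next lemma is the volume formula of \cite{IK}, written for an arbitrary cocycle.

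\begin{lem}\label{L:octa}
For every diagram $D$ of $L$, one has $\Theta(z(D))=\pm\langle\theta,E\rangle$.
\end{lem}

\begin{proof}
A kink contributes $\Theta(pe_xe_x)=0$, and the two crossings created by a second Reidemeister move contribute opposite terms. So we may assume that $D$ is connected, and that each component has both over- and under-crossings.

We can then use the triangulation of J.~Weeks \cite{We}, which has one tetrahedron for each corner of each crossing. Two vertices of this tetrahedron are the poles above and below the projection sphere. The other two are ideal, and correspond to the under-strand and the over-strand. Lift all tetrahedra so that they share the same lift of the upper pole, and label that lift by~$o$. The lift of the lower pole reached through a region is labeled by the color of this region. The ideal vertices are labeled by the colors of the arcs. Adjacent corners have opposite orientations. So, up to a global sign and the sign of the crossing, the four corners contribute
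\[\theta(o,p,x,y)-\theta(o,px,x,y)-\theta(o,py,x^y,y)+\theta(o,pxy,x^y,y).\]
Translating the last two terms by $y^{-1}$, one gets \eqref{E:Theta}.
\end{proof}

A primitive of $\theta$ is in general not invariant. It turns out that invariance under the over-arc alone is enough to trivialize $\Theta$ at a crossing.

\begin{lem}\label{L:primitive}
Let $b$ be a $2$-cochain on $U$ with $\delta b=\theta$. Put
\[\beta(pe_x)=b(o,\,p-px,\,x).\]
If $b$ is invariant under a meridian $y$, then $\Theta(pe_xe_y)=\beta(\partial(pe_xe_y))$ for all $p$ and $x$.
\end{lem}

\begin{proof}
Put $o'=oy^{-1}$. The coefficients of $o-o'$ and of $p-px$ sum to zero, so two of the four terms of $\delta b$ disappear:
\[\Theta(pe_xe_y)=b(o-o',p-px,y)-b(o-o',p-px,x).\]
By invariance, $b(o',p-px,y)=b(o,py-pxy,y)$. So the first term equals
\[b(o,p-py,y)-b(o,px-pxy,y)=\beta(pe_y)-\beta((px)e_y).\]
Similarly, $b(o',p-px,x)=b(o,py-pxy,x^y)$, which is $\beta((py)e_{x^y})$ because $xy=yx^y$. So $b(o-o',p-px,x)=\beta(pe_x)-\beta((py)e_{x^y})$. It remains to compare with \eqref{E:boundary}.
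\end{proof}

\section{Sparse retractions onto the companion group}\label{S:Retract}

From now until the end of Section~\ref{S:Self}, $L=K_1\cup K_2$ consists of two disjoint knots in the interior of $V$, with winding numbers $d_1,d_2\geqslant1$. Meridians of $K_i$ are said to be of \emph{type}~$i$.

Put $H=\pi_1(V\setminus L)$. The group $P$ injects into $H$, as one sees in homology. Thus
\[\Gamma=G*_PH.\]
Let $e\colon H\to\pi_1(V)=\ZZ$ be induced by the inclusion, so that $e(m)=0$ and $e(\ell)=1$.

If $d_i=1$, there is a retraction $\Gamma\to G$ killing the meridians of the other component. For larger $d_i$ we replace it with a cocycle over a finite set. This cocycle kills most meridians of $K_i$ as well.

\begin{prop}\label{P:retract}
For $i\in\{1,2\}$, there exist a finite $\Gamma$-set $\Omega_i$ and a map $\alpha_i\colon\Omega_i\times\Gamma\to G$ with the following properties.
\begin{enumerate}
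\item One has $\alpha_i(\omega,\gamma\gamma')=\alpha_i(\omega,\gamma)\,\alpha_i(\omega\gamma,\gamma')$, and $\alpha_i(\omega,g)=g$ for $g\in G$.
\item The set $N_i(\omega)=\{\gamma\in\Gamma:\alpha_i(\omega,\gamma)=1\}$ is a subgroup fixing $\omega$. It satisfies $N_i(\omega\gamma)=\gamma^{-1}N_i(\omega)\gamma$, and meets every conjugate of $G$ trivially.
\item A meridian of type different from $i$ lies in $N_i(\omega)$ for all~$\omega$. For a meridian $x$ of type~$i$, the proportion of $\omega\in\Omega_i$ with $x\notin N_i(\omega)$ is at most $1/d_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $d=d_i$, and let $V'\to V$ be the $d$-fold cyclic cover. The complement of the preimage of $L$ has group $H'=e^{-1}(d\ZZ)$, and $\partial V'$ has group $P'=\langle m,\ell^d\rangle$. The knot $K_i$ lifts to $d$ knots of winding number one, which are cyclically permuted by the deck group. Choose one of them,~$K'$. The map $H_1(\partial V')\to H_1(V'\setminus K')$ is an isomorphism, so we obtain a retraction
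\[\lambda\colon H'\to H_1(V'\setminus K')\cong P'.\]
It kills the meridians of all components of the preimage of $L$ other than~$K'$.

For $j\in\ZZ/d$ and $h\in H$, put
\[a(j,h)=\lambda\big(\ell^{\,j}\,h\,\ell^{-j-e(h)}\big)\,\ell^{\,e(h)}\in P.\]
Since $P$ is abelian, this does not depend on the integer representing $j$, and
\begin{equation}\label{E:a}
a(j,hh')=a(j,h)\,a(j+e(h),h'),\qquad e(a(j,h))=e(h),\qquad a(j,h)=h\ \text{ for }h\in P.
\end{equation}
Let $h\in H$ be a meridian of $K_i$. As $j$ runs over $\ZZ/d$, the element $\ell^jh\ell^{-j}$ is a meridian of each of the $d$ lifts of $K_i$ in turn. So $a(j,h)\neq1$ for at most one~$j$. For a meridian $h\in H$ of the other component, $a(j,h)=1$ for all~$j$.

By a theorem of E.~Hamilton \cite{Ha}, every abelian subgroup of the group of a Haken $3$-manifold is an intersection of subgroups of finite index. Hence some subgroup of finite index in $G$ contains $P'$ and none of $\ell,\ldots,\ell^{d-1}$. Its normal core $G_0$ satisfies $G_0\cap P\subseteq P'$. Put $\Omega_i=G/G_0$, with $G$ acting by right multiplication. The stabilizers for the action of $P$ lie in~$P'$. Choosing a base point in each $P$-orbit, we thus get a map $\kappa\colon\Omega_i\to\ZZ/d$ with
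\[\kappa(\omega h)=\kappa(\omega)+e(h)\qquad\text{for all }h\in P.\]
In particular, all fibers of $\kappa$ have the same size.

Let $G$ act on $\Omega_i\times G$ by right multiplication on both factors. Let $h\in H$ act by
\[(\omega,g)\,h=\big(\omega\,a(\kappa(\omega),h),\ g\,a(\kappa(\omega),h)\big).\]
By \eqref{E:a}, this is an action of $H$, and the two actions agree on~$P$. They therefore define an action of~$\Gamma$. It has the form
\[(\omega,g)\,\gamma=\big(\omega\,\alpha_i(\omega,\gamma),\ g\,\alpha_i(\omega,\gamma)\big),\]
since this is true for generators. This defines $\alpha_i$ and the $\Gamma$-action on $\Omega_i$, and proves~(1).

The set $N_i(\omega)$ is the stabilizer of $(\omega,g)$, for any~$g$. Since $G$ acts freely on $\Omega_i\times G$, we get~(2). Finally, write a meridian as $x=\gamma^{-1}h\gamma$, where $h\in H$ is a meridian of the same component. By (2), $x\in N_i(\omega)$ if and only if $a(\kappa(\omega\gamma^{-1}),h)=1$. As $\kappa(\omega\gamma^{-1})$ is equidistributed in $\ZZ/d$, this gives~(3).
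\end{proof}

Let $\Gamma$ act diagonally on $\Omega=\Omega_1\times\Omega_2$.

\begin{defn}
A meridian $x$ of type $i$ is \emph{active} at $\omega=(\omega_1,\omega_2)\in\Omega$ if $x\notin N_i(\omega_i)$. We denote by $\Lambda_\omega$ the subgroup of $\Gamma$ generated by the meridians that are inactive at~$\omega$.
\end{defn}

By Proposition~\ref{P:retract}, $x$ is active at $\omega$ if and only if $x^\gamma$ is active at $\omega\gamma$. Moreover,
\begin{equation}\label{E:Lambda}
\Lambda_\omega\subseteq N_1(\omega_1)\cap N_2(\omega_2),\qquad\Lambda_{\omega\gamma}=\gamma^{-1}\Lambda_\omega\gamma.
\end{equation}
Whether a meridian of type $i$ is active depends on $\omega_i$ only. Hence:

\begin{lem}\label{L:indep}
If $x$ and $y$ are meridians of different types, then the proportion of $\omega\in\Omega$ at which both are active is at most $1/(d_1d_2)$.
\end{lem}

No relation between $x$ and $y$ can spoil this estimate. This is our reason for using two independent copies of the construction.

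\section{The volume survives folding}\label{S:Fold}

Let $T$ be the Bass--Serre tree of $G*_PH$. Its edges are the cosets $P\gamma$. The edge $P\gamma$ joins the \emph{knot vertex} $G\gamma$ to the \emph{tube vertex} $H\gamma$. These vertices correspond to the lifts of $M$ and of $V\cap E$ to~$\wt E$.

From now on, $U=H\backslash\Gamma$ is the set of tube vertices. Every meridian fixes a tube vertex. It fixes no knot vertex, by parts (2) and (3) of Proposition~\ref{P:retract}. Since its fixed set is a subtree, condition \eqref{E:fixed} holds.

Fix a $G$-invariant $3$-cocycle $f$ on $P\backslash G$ with $|f|\leqslant1$. The edges at a knot vertex $v=G\gamma$ are the cosets $Pg\gamma$ with $g\in G$. So $f$ defines a cocycle on this set of edges:
\[f_v(Pg_0\gamma,\ldots,Pg_3\gamma)=f(Pg_0,\ldots,Pg_3).\]
It does not depend on the choice of $\gamma\in v$, and the family $(f_v)$ is $\Gamma$-equivariant.

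Each of our two cocycles $\alpha_k$ singles out an edge at $v$. For $k\in\{1,2\}$ and $\omega_k\in\Omega_k$, put
\[c_k(\omega_k,v)=P\,\alpha_k(\omega_k,\gamma^{-1})\,\gamma.\]
This is again independent of $\gamma\in v$, because $\alpha_k(\omega_k,\gamma^{-1}g^{-1})=\alpha_k(\omega_k,\gamma^{-1})g^{-1}$ for $g\in G$. For $\eta\in N_k(\omega_k)$ we have $\alpha_k(\omega_k,\eta^{-1}\gamma^{-1})=\alpha_k(\omega_k,\gamma^{-1})$, and therefore
\begin{equation}\label{E:cone}
c_k(\omega_k,v\eta)=c_k(\omega_k,v)\,\eta.
\end{equation}

We now fold $T$ along the inactive meridians.

\begin{lem}\label{L:fold}
For every $\omega\in\Omega$, the quotient graph $T_\omega=T/\Lambda_\omega$ is a tree. The projection $T\to T_\omega$ maps the edges at a knot vertex $v$ bijectively onto the edges at its image $\bar v$. The cocycle $f_{\bar v}$ and the edges $c_k(\omega_k,\bar v)$ obtained through this bijection depend on $\bar v$ only.
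\end{lem}

\begin{proof}
The group $\Lambda_\omega$ acts without inversions, and is generated by elements fixing vertices. So the quotient is a tree \cite[\S I.5.4]{Se}. By \eqref{E:Lambda} and Proposition~\ref{P:retract}(2), $\Lambda_\omega$ acts freely on the knot vertices, which gives the second statement. The third one follows from the equivariance of $(f_v)$, and from \eqref{E:Lambda} and \eqref{E:cone}.
\end{proof}

For $z\in U$ and a knot vertex $\bar v$ of $T_\omega$, let $\pi_{\bar v}z$ be the first edge of the geodesic from $\bar v$ to the image of~$z$. Define cochains on $U$ by
\begin{align*}
\theta_\omega(z_0,z_1,z_2,z_3)&=\sum_{\bar v}f_{\bar v}(\pi_{\bar v}z_0,\pi_{\bar v}z_1,\pi_{\bar v}z_2,\pi_{\bar v}z_3),\\
b^k_\omega(z_0,z_1,z_2)&=\sum_{\bar v}f_{\bar v}\big(c_k(\omega_k,\bar v),\pi_{\bar v}z_0,\pi_{\bar v}z_1,\pi_{\bar v}z_2\big),
\end{align*}
where $\bar v$ runs over the knot vertices of~$T_\omega$. Since $f$ is alternating, a term can be non-zero only if $\pi_{\bar v}z_0,\pi_{\bar v}z_1,\pi_{\bar v}z_2$ are distinct. In that case $\bar v$ is the median of the images of $z_0,z_1,z_2$. So each sum has at most one non-zero term.

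\begin{lem}\label{L:cochains}
For $\omega\in\Omega$ and $k\in\{1,2\}$, the following statements hold.
\begin{enumerate}
\item One has $\delta b^k_\omega=\theta_\omega$ and $|b^k_\omega|\leqslant1$.
\item The cochain $b^k_\omega$ does not change when one of its arguments is translated by an element of $\Lambda_\omega$.
\item One has $\theta_{\omega\gamma}(z_0\gamma,\ldots,z_3\gamma)=\theta_\omega(z_0,\ldots,z_3)$ for all $\gamma\in\Gamma$.
\item One has $b^k_{\omega\gamma}(z_0\gamma,z_1\gamma,z_2\gamma)=b^k_\omega(z_0,z_1,z_2)$ for all $\gamma\in N_k(\omega_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The equality in (1) is the cocycle identity for $f_{\bar v}$, applied to the five edges $c_k(\omega_k,\bar v),\pi_{\bar v}z_0,\ldots,\pi_{\bar v}z_3$ and summed over $\bar v$. The bound follows from the observation on medians. Statement (2) holds because only the images in $T_\omega$ enter the definition. By \eqref{E:Lambda}, translation by $\gamma$ induces an isomorphism $T_\omega\to T_{\omega\gamma}$. It respects the cocycles $f_{\bar v}$, whence~(3). If $\gamma\in N_k(\omega_k)$, then $\omega_k\gamma=\omega_k$, and by \eqref{E:cone} this isomorphism respects the edges $c_k$ as well. This gives~(4).
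\end{proof}

Averaging over $\Omega$, put
\[\theta=\frac1{|\Omega|}\sum_{\omega}\theta_\omega,\qquad b^k=\frac1{|\Omega|}\sum_{\omega}b^k_\omega.\]

\begin{prop}\label{P:volume}
The cochain $\theta$ is a $\Gamma$-invariant cocycle on $U$, and $\langle\theta,E\rangle=\langle f,M\rangle$. Each $b^k$ is a primitive of $\theta$, and is invariant under all meridians of type different from~$k$.
\end{prop}

\begin{proof}
The statements on coboundaries and invariance follow from Lemma~\ref{L:cochains} and Proposition~\ref{P:retract}(3), since $\Gamma$ permutes~$\Omega$.

Let $\wt M\subset\wt E$ be the lift of $M$ corresponding to the knot vertex $v_0=G$. To compute $\langle\theta,E\rangle$, choose the labeling $\nu\colon\wt E\to U$ as follows. Send each lift of $V\cap E$ to its tube vertex. Send the interior of $\wt M$, in any $G$-equivariant way, to the set of neighbors of~$v_0$. Then extend by equivariance.

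Represent the fundamental class of $E$ by the sum of fundamental cycles of $M$ and of $V\cap E$. A simplex in $V\cap E$ contributes nothing, since its four labels coincide. A simplex in $M$ lifts to $\wt M$, and its labels are then neighbors of $v_0$. These neighbors form a copy of $P\backslash G$, which by Lemma~\ref{L:fold} injects into the set of neighbors of $\bar v_0$ in $T_\omega$. On four such labels only the vertex $\bar v_0$ can contribute to $\theta_\omega$, and it contributes the value of~$f$. This holds for every $\omega$, so the total is $\langle f,M\rangle$.
\end{proof}

\section{Self-crossings do not contribute}\label{S:Self}

Let $\Theta$ be the rack cochain \eqref{E:Theta} associated with $\theta$. For $k\in\{1,2\}$, put
\[\beta^k_\omega(pe_x)=b^k_\omega(o,p-px,x),\qquad\beta^k(pe_x)=b^k(o,p-px,x).\]
Thus $\beta^k$ is the average of the $\beta^k_\omega$. We first show that $\beta^k$ hardly changes when a strand passes under the other component.

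\begin{lem}\label{L:small}
If $x$ and $y$ are meridians of different types, then for all $p\in U$ and $k\in\{1,2\}$,
\[\big|\beta^k((py)e_{x^y})-\beta^k(pe_x)\big|\leqslant\frac4{d_1d_2}.\]
\end{lem}

\begin{proof}
Since $y$ permutes $\Omega$, the difference is the average over $\omega$ of
\[\Delta_\omega=b^k_{\omega y}(o,\,py-pyx^y,\,x^y)-b^k_\omega(o,\,p-px,\,x).\]
By Lemma~\ref{L:cochains}(1), $|\Delta_\omega|\leqslant4$.

Suppose $x$ is inactive at $\omega$. Then $x\in\Lambda_\omega$ and $x^y\in\Lambda_{\omega y}$, so both terms vanish by Lemma~\ref{L:cochains}(2).

Suppose $y$ is inactive at $\omega$. Then $\omega y=\omega$ and $y\in\Lambda_\omega$. The points $py$, $pyx^y=pxy$, and the fixed point of $x^y$ are the translates by $y$ of $p$, $px$, and the fixed point of~$x$. So the two terms are equal, again by Lemma~\ref{L:cochains}(2).

Hence $\Delta_\omega=0$ unless both meridians are active, and Lemma~\ref{L:indep} concludes.
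\end{proof}

We now use on each component the primitive coming from the other one:
\[\beta(pe_x)=\begin{cases}\beta^2(pe_x)&\text{if $x$ has type $1$,}\\ \beta^1(pe_x)&\text{if $x$ has type $2$,}\end{cases}
\qquad\qquad\Phi=\Theta-\beta\circ\partial.\]

\begin{prop}\label{P:Phi}
If $x$ and $y$ have the same type, then $\Phi(pe_xe_y)=0$. If they have different types, then $|\Phi(pe_xe_y)|\leqslant8/(d_1d_2)$.
\end{prop}

\begin{proof}
Let $j$ be the type of $y$, and $k$ the other index. By Proposition~\ref{P:volume}, $b^k$ is invariant under~$y$. Lemma~\ref{L:primitive} thus gives
\[\Phi(pe_xe_y)=(\beta^k-\beta)\big(pe_y-(px)e_y-pe_x+(py)e_{x^y}\big).\]
The cochains $\beta^k$ and $\beta$ agree on meridians of type~$j$. So the first two terms vanish, and if $x$ has type $j$, so do the last two. If $x$ has type $k$, then
\[\Phi(pe_xe_y)=(\beta^k-\beta^j)\big((py)e_{x^y}-pe_x\big),\]
and we apply Lemma~\ref{L:small} twice.
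\end{proof}

\begin{thm}\label{T:mixed}
Let $K_1,K_2$ be disjoint knots in $V$ with winding numbers $d_1,d_2\geqslant1$. Then every diagram of $K_1\cup K_2$ has at least $d_1d_2\|C\|/8$ crossings between $K_1$ and~$K_2$.
\end{thm}

\begin{proof}
Suppose a diagram $D$ has $n$ such crossings. Since $z(D)$ is a cycle, $\Phi$ and $\Theta$ agree on it. By Proposition~\ref{P:volume}, Lemma~\ref{L:octa}, and Proposition~\ref{P:Phi},
\[|\langle f,M\rangle|=|\langle\theta,E\rangle|=|\Theta(z(D))|=|\Phi(z(D))|\leqslant\frac{8n}{d_1d_2}.\]
Now take the supremum over $f$, using Lemma~\ref{L:dual}.
\end{proof}

\section{The volume bounds the asymptotic crossing number}\label{S:Main}

Theorem~\ref{T:mixed} counts crossings of both kinds between the two components, whereas $\Ov$ counts one kind only. As self-crossings cost nothing, it is easy to pass from one count to the other.

\begin{lem}\label{L:clasp}
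If a link $K_1\cup K_2$ has a diagram in which $K_1$ passes over $K_2$ exactly $n$ times, then it has a diagram with exactly $2n$ crossings between $K_1$ and~$K_2$.
\end{lem}

\begin{proof}
Use coordinates $(t_1,t_2,t_3)$, the given diagram being the projection along the $t_3$-axis. Without changing this diagram, push $K_2$ into $\{t_3>1\}$ and $K_1$ into $\{t_3<-1\}$, except near the $n$ crossings where $K_1$ is on top. The link then meets the slab $|t_3|\leqslant1$ in $n$ clasps, which lie in disjoint thin vertical cylinders. Each clasp consists of an arch of $K_1$ coming from below, hooked with an inverted arch of $K_2$ coming from above.

By an isotopy preserving $t_3$, line up the cylinders along the $t_1$-axis, and turn each of them so that its clasp shows two crossings when projected along the $t_2$-axis. This projection preserves~$t_3$. Above the slab it shows only $K_2$, and below the slab only~$K_1$. After a small perturbation, it is the required diagram.
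\end{proof}

\begin{thm}\label{T:main}
For every non-trivial knot $C$, one has
\[\AC(C)\geqslant\frac{\|C\|}{16}.\]
In particular, $\AC(C)\geqslant\Vol(S^3\setminus C)/(16v_3)$ if $C$ is hyperbolic.
\end{thm}

\begin{proof}
Let $L_1,L_2\subset V$ be disjoint links with winding numbers $d_1,d_2$, and take a diagram realizing $\Ov(L_1,L_2)$. Let $K$ be a component of $L_1$, and $K'$ a component of~$L_2$, with winding numbers $w(K)$ and $w(K')$. We claim that $K$ passes over $K'$ at least $|w(K)w(K')|\,\|C\|/16$ times. If one of the winding numbers is zero, there is nothing to prove. Otherwise, orient both knots so that their winding numbers are positive, and apply Lemma~\ref{L:clasp} and Theorem~\ref{T:mixed}. Summing over all pairs of components, we get
\[\Ov(L_1,L_2)\geqslant\Big(\sum_K|w(K)|\Big)\Big(\sum_{K'}|w(K')|\Big)\frac{\|C\|}{16}\geqslant|d_1d_2|\,\frac{\|C\|}{16}.\qedhere\]
\end{proof}

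\begin{cor}\label{C:sat}
Every knot or link $K\subset V$ of winding number $w$ satisfies
\[c(K)\geqslant\frac{w^2\,\|C\|}{16}.\]
\end{cor}

\begin{proof}
Take a minimal diagram of $K$, and let $K'$ be the blackboard parallel of $K$, close enough to $K$ to lie in~$V$. It has winding number $w$, and $K$ passes over $K'$ exactly $c(K)$ times. Hence $c(K)\geqslant w^2\AC(C)$.
\end{proof}

Thus, if $\|C\|\geqslant\mu\,c(C)$ for some $\mu>0$, then
\[\frac{\mu}{16}\,c(C)\leqslant\AC(C)\leqslant c(C),\qquad c(K)\geqslant\frac{\mu}{16}\,w^2c(C).\]
These estimates apply in cases where the genus gives no information.

\begin{example}\label{Ex:double}
By \cite{CKP}, there are hyperbolic weaving knots $J_n$ with $c(J_n)\to\infty$ and $\Vol(S^3\setminus J_n)/c(J_n)\to v_8$. Let $C_n$ be the Whitehead double of $J_n$, taken with the blackboard framing of a minimal diagram. Then $C_n$ has genus one, and $c(C_n)\leqslant4c(J_n)+2$. Moreover, $\|C_n\|\geqslant\|J_n\|$ by the additivity of simplicial volume along incompressible tori \cite{So}. Since $v_8/(64v_3)>1/18$, for large $n$ we obtain
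\[\AC(C_n)\geqslant\frac{c(C_n)}{18},\qquad c(K)\geqslant\frac{w^2\,c(C_n)}{18}\]
for all satellites $K$ of $C_n$ of winding number $w$. The genus bound only gives $\AC(C_n)\geqslant1$. Theorem~\ref{T:main} also shows that $\AC$ is unbounded on hyperbolic knots of genus one, since M.~Brittenham \cite{Br} constructed such knots with arbitrarily large volume.
\end{example}

\begin{rem}
The knots $J_n$ show that the linear growth in Theorem~\ref{T:main} is optimal. Indeed, $\AC\leqslant c$, so the constant $1/16$ cannot be replaced with anything larger than $v_3/v_8\approx0.277$.
\end{rem}

Finally, we return to the problem that motivated the definition of $\AC$. Let $V\subset\RR^3$ be a smooth solid torus with core $C$. Let $\xi$ be a smooth divergence-free vector field on $V$, tangent to the boundary, with flux $\varphi$ through a meridian disk. Freedman and He \cite{FH} proved that
\[\int_V|\xi|^{3/2}\geqslant A\,|\varphi|^{3/2}\,\AC(C)^{3/4}\]
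for a universal constant $A>0$. Theorem~\ref{T:main} turns this into a geometric estimate:

\begin{cor}
With these notations,
\[\int_V|\xi|^{3/2}\geqslant\frac A8\,|\varphi|^{3/2}\,\|C\|^{3/4}.\]
\end{cor}

\end{document}
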